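\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[scale=0.75]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{unthm}{Theorem}
\newtheorem*{uncon}{Conjecture}
\theoremstyle{definition}
\newtheorem{obs}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\cupl}{cup}
\DeclareMathOperator{\capl}{cap}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[The Erd\H{o}s--Szekeres problem up to a quasi-polynomial factor]{The Erd\H{o}s--Szekeres problem for points and non-crossing convex sets, up to a quasi-polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
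We show that among any $2^{n+O(\log^3 n)}$ non-crossing convex bodies in the plane, every three of which are convexly independent, some $n$ are convexly independent. The same bound holds for generalized configurations, and in particular for point sets in the Euclidean plane. The conjecture of Erd\H{o}s and Szekeres is therefore correct up to a quasi-polynomial factor. The best previous error terms in the exponent were $O(n^{1/3})$ for point sets, due to Hu, Shao and Shen, and $O(\sqrt{n\log n})$ for generalized configurations and convex bodies, due to Holmsen, Mojarrad, Pach and Tardos.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Points in convex position}
A finite family of points or convex sets in the plane is \df{convexly independent} if none of its members lies in the convex hull of the rest. Let $f(n)$ be the least number such that any $f(n)$ points in the plane, no three on a line, include $n$ convexly independent ones. Erd\H{o}s and Szekeres \cite{ES35,ES60} proved that $2^{n-2}+1\le f(n)\le\binom{2n-4}{n-2}+1$, and they expected the lower bound to be the truth.

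\begin{uncon}[Erd\H{o}s--Szekeres]
$f(n)=2^{n-2}+1$.
\end{uncon}

This is known for $n\le 6$ \cite{SP}. The base of the exponential was settled by Suk \cite{Suk}, who showed that $f(n)\le 2^{n+O(n^{2/3}\log n)}$. Holmsen, Mojarrad, Pach and Tardos \cite{HMPT} lowered the error term in the exponent to $O(\sqrt{n\log n})$, and the best bound to date is very recent.

\begin{unthm}[Hu--Shao--Shen \cite{HSS}]
$f(n)\le 2^{n+O(n^{1/3})}$.
\end{unthm}

\subsection{Generalized configurations}
Goodman and Pollack \cite{GP81} posed the same problem for \df{generalized configurations}. These are finite point sets in which pairs of points are joined by the members of a pseudoline arrangement instead of by straight lines. We write $g(n)$ for the analogue of $f(n)$ in this setting. Every point set is a generalized configuration, so $f(n)\le g(n)$, and Goodman and Pollack conjectured that equality holds.

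\begin{unthm}[Holmsen--Mojarrad--Pach--Tardos \cite{HMPT}]
$g(n)\le 2^{n+O(\sqrt{n\log n})}$.
\end{unthm}

\subsection{Disjoint and non-crossing convex bodies}
A \df{body} is a compact convex set in the plane. Let $h_0(n)$ be the least number such that any $h_0(n)$ pairwise disjoint bodies, every three of which are convexly independent, include $n$ convexly independent ones. Bisztriczky and Fejes T\'oth \cite{BFT} proved that this number exists and conjectured that it equals $f(n)$. Pach and T\'oth \cite{PT} allowed the bodies to overlap, provided they are \df{non-crossing}, that is, every two have exactly two common supporting tangents. The resulting number $h_1(n)$ turns out to be one we have already met.

\begin{unthm}[Dobbins--Holmsen--Hubard \cite{DHH}]
$h_1(n)=g(n)$ for all $n\ge3$.
\end{unthm}

Altogether, the bounds known so far are
\[
2^{n-2}+1\le f(n)\le h_0(n)\le h_1(n)=g(n)\le 2^{n+O(\sqrt{n\log n})},
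\qquad f(n)\le 2^{n+O(n^{1/3})}.
\]

\subsection{Our results}
We replace both error terms by a power of the logarithm. All logarithms are to base $2$.

\begin{theorem}\label{main}
$g(n)\le 2^{n+O(\log^3 n)}$.
\end{theorem}

Together with the theorem of Dobbins, Holmsen and Hubard this gives
\[
2^{n-2}+1\le f(n)\le h_0(n)\le h_1(n)=g(n)\le 2^{n+O(\log^3 n)}.
\]
Thus each of the three conjectures above holds up to a factor $n^{O(\log^2 n)}$. The conjectures themselves remain open.

We outline the proof. The lengths of the cups and caps that end at a point trace out a lattice path, and distinct points get distinct paths. This encoding goes back to Moshkovitz and Shapira \cite{MS} and Norin and Yuditsky \cite{NY}. Baek and Balko \cite{BB} used it to obtain the exact threshold $2^{n-2}+1$ for a relaxed notion of polygon. The paths have length about $2n$, and we would like to shorten them to about $n$ while losing few points.

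The closest earlier work is \cite{HSS}. There the excess of the length over $n$ is repeatedly reduced by a constant factor, by joining chains from a left and a right part of the set into a convex polygon. Our proof has the same outline. In particular, section~\ref{closing} is a variant of the geometric reduction in \cite{HSS}, applied to two sets that are placed like the mutually avoiding sets in Suk's argument \cite{Suk}. The count in Lemma~\ref{tame} also has a counterpart in \cite{HSS}. However, each round of that proof retains a single family of paths that are all close to one another. At excess $d$ this costs a factor $2^{O(\sqrt{n/d}+\log d)}$, which leads to the error term $n^{1/3}$.

We avoid this selection by means of two new steps. First, we keep many clusters of points at once, each with its own encoding, and ask only that paths from different clusters be far apart. We show that all clusters can be shortened simultaneously without losing this property (section~\ref{compression}). Second, we find a suitable left and right part inside a cluster by a binary search, in such a way that few other paths of the cluster come near the chosen ones (section~\ref{search}). The chosen part can then be split off as a new cluster, and the search repeated in what is left.

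\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Wiring diagrams}
A generalized configuration in which every triple is convexly independent has a dual \df{wiring diagram}; see \cite{GP84} and \cite[Section 2]{DHH}. This is a family $P$ of graphs of continuous functions on $[0,1]$, called \df{wires}, one for each point. Any two wires $p,q$ meet exactly once, and there they cross. We think of the variable as time and denote the time of this crossing by $\tau(p,q)$. The crossing times are distinct and lie in $(0,1)$.

We use one standard fact about this duality: \emph{a set of points is convexly independent if each of its wires appears on the upper or the lower envelope of the wires of the set.} In the Euclidean case one may think of the point $(u,v)$ as the line $t\mapsto ut-v$, so that time is slope.

Write $p<q$ if $p$ starts above $q$. A sequence of wires $p_0,\dots,p_m$ with
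\[
\tau(p_0,p_1)<\tau(p_1,p_2)<\dots<\tau(p_{m-1},p_m)
\]
is a \df{cup} if $p_0<\dots<p_m$, and a \df{cap} if $p_0>\dots>p_m$. It goes \df{from} $p_0$ \df{to} $p_m$, its \df{crossings} are the $m$ displayed ones, and its \df{length} is $m$. A single wire is both a cup and a cap, of length $0$. For a nonempty set $Y$ of wires, $\cupl(Y)$ and $\capl(Y)$ denote the largest lengths of a cup and of a cap in $Y$. Turning the diagram upside down exchanges cups and caps.

\begin{obs}\label{polygon}
Let $p<q$. A cup of length $l$ from $p$ to $q$ and a cap of length $m$ from $q$ to $p$ together consist of $l+m$ convexly independent wires.
\end{obs}

\begin{proof}
Let the cup be $p_0,\dots,p_l$. After its $i$-th crossing and before its $(i+1)$-st, the heights of the wires increase from $p_0$ to $p_i$ and decrease from $p_i$ to $p_l$. So each wire of the cup is at some time its highest wire, and no wire of the cup is ever below both $p$ and $q$. Symmetrically, each wire of the cap is at some time its lowest wire, and none is ever above both $p$ and $q$. It follows that the cup and the cap share only $p$ and $q$. It also follows that all wires of the cup appear on the upper envelope of the union, and all wires of the cap on the lower envelope.
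\end{proof}

From now on $P$ is a wiring diagram with no $n$ convexly independent wires. Two wires always form a cup and a cap, so Observation~\ref{polygon} shows that $\cupl(P)<n$ and $\capl(P)<n$.

\subsection{Schedules}
We order $\mathbb{Z}^2$ coordinatewise, and say that $z$ is \df{before} $w$, and $w$ is \df{after} $z$, if $z\le w$ and $z\ne w$. The coordinates of $z$ are $x(z)$ and $y(z)$, and its \df{level} is $x(z)+y(z)$. An \df{$(a,b)$-path} is a lattice path from $(0,0)$ to $(a,b)$ with unit east and north steps. Its point at level $s$ is denoted by $\pi(s)$, where $\pi$ is the path.

An \df{$(a,b)$-schedule} on a set $Q\subset P$ assigns to each $p\in Q$ an $(a,b)$-path $\pi_p$, along which $p$ moves one step at a time. The steps of all the wires take place at distinct times in $(0,1)$, none of which is a crossing time. The position of $p$ at time $t$ is $z_p(t)=(x_p(t),y_p(t))$, taken to be right-continuous. We require that for all $p<q$ in $Q$,
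\begin{equation}\label{S}
x_p(\tau)<x_q(\tau)\quad\text{and}\quad y_p(\tau)>y_q(\tau),\qquad\text{where }\tau=\tau(p,q).
\end{equation}
A schedule on $Q$ restricts to every subset of $Q$. A \df{pin} of $Q$ is a lattice point that lies on $\pi_p$ for all $p\in Q$.

\begin{obs}\label{complete}
Suppose that nondecreasing maps $z_p\colon[0,1]\to\{0,\dots,a\}\times\{0,\dots,b\}$, for $p\in Q$, satisfy \eqref{S}. Then $Q$ has an $(a,b)$-schedule in which $\pi_p$ contains every value of $z_p$.
\end{obs}

Indeed, the values of $z_p$ form a chain, which extends to an $(a,b)$-path. We let $p$ traverse this path so that it is at the prescribed point at each crossing time.

\begin{obs}\label{start}
If $a,b\ge n$, then $P$ has an $(a,b)$-schedule.
\end{obs}

For this, let $x_p(t)$ and $y_p(t)$ be the largest lengths of a cup and of a cap that end at $p$ and have all their crossings at times at most $t$. Let $p<q$. A cup counted by $x_p(\tau(p,q))$ can be continued to $q$, and a cap counted by $y_q(\tau(p,q))$ can be continued to $p$. So \eqref{S} holds and Observation~\ref{complete} applies.

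\begin{obs}\label{basic}
Let $Q$ have an $(a,b)$-schedule, and let $w$ be a pin of $Q$.
\begin{enumerate}
\item Distinct wires of $Q$ have distinct paths.
\item Two incomparable points on paths of $Q$ are both before $w$ or both after $w$. In particular, we may speak of a crossing of two wires of $Q$ as being before or after $w$. In a cup or a cap, the crossings before $w$ come first.
\item If a cup in $Q$ from $p$ to $q$ has its first crossing at time $t$ and its last at time $t'$, then its length is at most $x_q(t')-x_p(t)$. Hence at most $x(w)$ crossings of a cup are before $w$, and at most $a-x(w)$ are after $w$. The same holds for caps, with $y$ and $b$ in place of $x$ and $a$.
\end{enumerate}
\end{obs}

\begin{proof}
By \eqref{S} the positions of two wires at their crossing are incomparable, which gives (1). For (2), both points are comparable with $w$, and $u\le w\le v$ would make $u$ and $v$ comparable. The last assertion of (2) holds because consecutive crossings share a wire. For (3), follow the cup. The $x$-coordinate of the current wire goes up by at least one at each crossing and does not go down in between.
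\end{proof}

We measure the distance between two $(a,b)$-paths by
\[
d(\pi,\pi')=\max_{0\le s\le a+b}|x(\pi(s))-x(\pi'(s))|,
\]
and we write $d(p,q)$ for $d(\pi_p,\pi_q)$. This is a metric, and it is unchanged if $x$ is replaced by $y$.

\begin{obs}\label{box}
Let $R\ge1$. Then $d(\pi,\pi')\ge R$ if and only if there are a point $u$ on one of the paths and a point $v$ on the other with $x(v)-x(u)\ge R$ and $y(u)-y(v)\ge R$.
\end{obs}

If the distance is at least $R$, take $u$ and $v$ on a common level. Conversely, given $u$ and $v$, let $v'$ be the point at the level of $u$ on the path of $v$. If $v'\ge v$ then $x(v')\ge x(u)+R$, and if $v'\le v$ then $y(v')\le y(u)-R$.

\subsection{Systems}\label{systems}
Let $R\ge1$ be an integer. An \df{$(a,b,R)$-system} is a set of wires partitioned into \df{clusters}, each with its own $(a,b)$-schedule, such that $d(p,q)\ge R$ whenever $p$ and $q$ are in different clusters. Condition \eqref{S} is not imposed between clusters. Nevertheless all the paths are distinct, so a system has at most $2^{a+b}$ wires.

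We may assume that $n\ge2^{13}$, and we fix
\[
L=\lceil\log n\rceil+2,\qquad k=500L.
\]
For the rest of the paper the parameters $a$, $b$, $R$ and $M$ satisfy
\begin{equation}\label{params}
M=a+b=n+kR,\qquad 1\le R\le\lceil n/k\rceil .
\end{equation}
Then $L\ge15$ and $M+1\le 2n+k+1\le 2^L$. In particular, the rectangle $[0,a]\times[0,b]$ has at most $2^L$ lattice points on each level, and fewer than $2^{2L}$ in all. The theorem follows by iterating the next lemma.

\begin{lemma}\label{round}
Let $R\ge8$ and $\delta=\lfloor R/8\rfloor$. If there is an $(a,b,R)$-system with $N\ge2^n$ wires, then there is an $(a',b',R-\delta)$-system with $a'+b'=n+k(R-\delta)$ and at least $2^{-1010L^2}N$ wires.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Put $R=\lceil n/k\rceil$. By Observation~\ref{start}, $P$ is an $(n,kR,R)$-system with a single cluster. Apply Lemma~\ref{round} for as long as its hypotheses hold. Each application multiplies $R$ by at most $15/16$, and $(15/16)^{11}<1/2$, so there are at most $11L$ applications. The last system has fewer than $2^n$ wires or has $R\le7$. In both cases it has at most $2^{n+7k}$ wires. Therefore
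\[
\log|P|\le n+7k+11L\cdot1010L^2\le n+12000L^3 . \qedhere
\]
\end{proof}

Lemma~\ref{round} is proved in three steps, and we need a little more terminology to state them. Put
\[
r=5LR,\qquad \Lambda=10r .
\]
A \df{section} of a path is its part between the levels $i\Lambda$ and $(i+1)\Lambda$, where $i\ge0$ is an integer and $(i+1)\Lambda\le M$. A section is \df{flat} if it has at most $r$ east steps or at most $r$ north steps. A set $Q$ with a schedule is \df{tame} if the first point of every flat section of every path of $Q$ is a pin of $Q$. Subsets of tame sets are tame. For $Y\subset Q$, the \df{neighborhood} of $Y$ in $Q$ is
\[
\Gamma(Y)=\{v\in Q: d(v,p)\le R\text{ for some }p\in Y\}.
\]

\begin{lemma}\label{tame}
From an $(a,b,R)$-system with $N\ge2^n$ wires one can select at least $2^{-41L}N$ wires so that all clusters become tame.
\end{lemma}

\begin{lemma}\label{short}
Let $Q$ be a nonempty tame set with an $(a,b)$-schedule. Then there is a nonempty $Y\subset Q$ with
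\[
|\Gamma(Y)|\le2^{5L^2}|Y|\qquad\text{and}\qquad \cupl(Y)+\capl(Y)\le M-kR/4 .
\]
\end{lemma}

\begin{lemma}\label{compress}
Let $1\le\delta<R$ be an integer. Suppose that an $(a,b,R)$-system has $N\ge1$ wires and that $\cupl(Y)\le a-k\delta$ for every cluster $Y$. Then there is an $(a-k\delta,b,R-\delta)$-system with at least $2^{-2kL}N$ wires. The symmetric statement holds for caps and $b$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{round}]
First apply Lemma~\ref{tame}. Then treat each cluster $Q$ as follows. Take a set $Y$ from Lemma~\ref{short}, declare it a new cluster, delete $\Gamma(Y)$ from $Q$, and repeat until $Q$ is empty. The new clusters contain at least a $2^{-5L^2}$ fraction of the wires. Any two of them are at distance at least $R$, whether or not they came from the same old cluster.

Since $k\delta\le kR/8$, each new cluster $Y$ has $\cupl(Y)\le a-k\delta$ or $\capl(Y)\le b-k\delta$. Keep the clusters of whichever kind accounts for more wires, and apply Lemma~\ref{compress}. The logarithm of the total loss is at most $41L+5L^2+1+1000L^2\le1010L^2$.
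\end{proof}

We prove Lemmas~\ref{tame} and~\ref{compress} next. Lemma~\ref{short}, where the convex polygon is found, is the subject of section~\ref{search}.

\subsection{Flat sections}
\begin{proof}[Proof of Lemma \ref{tame}]
The number of flat sequences of $\Lambda$ steps is at most
\[
2\sum_{i\le\Lambda/10}\binom{\Lambda}{i}\le2\cdot2^{0.47\Lambda}\le2^{\Lambda/2},
\]
by the entropy bound for binomial sums and because $\Lambda\ge50$. So the number of paths with $21$ or more flat sections is at most
\[
2^{21L}\cdot2^{M-21\Lambda/2}=2^{M-(525R-21)L}\le2^{M-kR-1}=2^{n-1}.
\]
The paths of a system are distinct, so at least $N/2$ wires have at most $20$ flat sections. Classify these wires by the set of first points of their flat sections. There are at most $2^{40L}$ classes, and we keep a largest one.
\end{proof}

\subsection{Shortening the paths}\label{compression}
We wish to remove $k\delta$ columns from the rectangle. Done separately in each cluster, this could change the distance between two clusters by as much as $k\delta$, which may be far more than $R$. We therefore arrange that all clusters lose their columns at nearly the same places.

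\begin{proof}[Proof of Lemma \ref{compress}]
For a wire $p$, let $\ell_p(t)$ be the largest length of a cup in the cluster of $p$ that ends at $p$ and has all its crossings at times at most $t$. The difference $x_p(t)-\ell_p(t)$ is $0$ at time $0$ and at least $k\delta$ at time $1$. It increases only when $p$ steps east, and then by one. For $0\le i\le k$, let $t_i(p)$ be the first time at which it equals $i\delta$.

Classify the wires of the whole system by the sequence of points $z_p(t_1(p)),\dots,z_p(t_k(p))$. There are at most $2^{2kL}$ classes. Keep a largest one, call its sequence $w_1,\dots,w_k$, and put $w_0=(0,0)$. These points lie on the path of every retained wire $p$, and
\begin{equation}\label{marks}
\ell_p(t_i(p))=x(w_i)-i\delta\qquad(0\le i\le k).
\end{equation}
Here $\ell_p$ still refers to the cluster as it was before the selection. Since $\ell_p$ is nondecreasing, $x(w_i)-x(w_{i-1})\ge\delta$.

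For $1\le i\le k$, let \df{stage $i$} consist of the lattice points $z$ with $w_{i-1}\le z\le w_i$ and $z\ne w_i$. Let stage $k+1$ consist of the points $z\ge w_k$. Every point of a retained path lies in exactly one stage. By the argument for Observation~\ref{basic}(2), two incomparable points on retained paths lie in the same stage, and neither is one of the $w_i$. In particular, each crossing within a retained cluster has a well-defined stage.

For a retained wire $p$ and $1\le i\le k$, let $\ell^i_p(t)$ be the largest length of a cup of retained wires of its cluster that ends at $p$ and has all its crossings in stage $i$ and at times at most $t$. We claim that
\begin{equation}\label{stage}
\ell^i_p(t)\le x(w_i)-x(w_{i-1})-\delta .
\end{equation}
This is clear for cups of length $0$. Consider such a cup of length $m\ge1$, from $q$ to $p$. Its first crossing is later than $t_{i-1}(q)$ and its last is earlier than $t_i(p)$. We can therefore prefix it with a cup of length $\ell_q(t_{i-1}(q))$, which shows that $\ell_q(t_{i-1}(q))+m\le\ell_p(t_i(p))$. Now \eqref{stage} follows from \eqref{marks}.

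We leave $y_p$ unchanged and replace $x_p$ by
\[
x'_p(t)=
\begin{cases}
\max\bigl\{x_p(t)-i\delta,\ x(w_{i-1})-(i-1)\delta+\ell^i_p(t)\bigr\}&\text{if $z_p(t)$ is in stage $i\le k$,}\\
x_p(t)-k\delta&\text{if $z_p(t)$ is in stage $k+1$.}
\end{cases}
\]
The function $x'_p$ is nondecreasing within each stage. In stage $i\le k$ its values lie between $x(w_{i-1})-(i-1)\delta$ and $x(w_i)-i\delta$, by \eqref{stage}. So it is nondecreasing throughout, with values in $\{0,\dots,a-k\delta\}$.

Let $p<q$ be retained wires of one cluster, crossing in stage $i$. If $i\le k$, then at the time of the crossing both terms of the maximum are strictly larger for $q$ than for $p$. For the second term this holds because the cup ending at $p$ can be continued to $q$. If $i=k+1$, both coordinates $x_p$ and $x_q$ are shifted by the same amount. Thus \eqref{S} holds. Observation~\ref{complete} now gives each cluster an $(a-k\delta,b)$-schedule whose paths contain all the points $(x'_p(t),y_p(t))$.

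It remains to check the distances between clusters. In stage $i\le k$, Observation~\ref{basic}(3) gives $\ell^i_p(t)\le x_p(t)-x(w_{i-1})$. Hence in every stage $i$, including $i=k+1$,
\begin{equation}\label{move}
x_p(t)-i\delta\le x'_p(t)\le x_p(t)-(i-1)\delta .
\end{equation}
Take retained wires from different clusters. By Observation~\ref{box} we can name them $p$ and $q$ so that, for some times $t$ and $t'$,
\[
x_q(t')-x_p(t)\ge R\qquad\text{and}\qquad y_p(t)-y_q(t')\ge R .
\]
The points $z_p(t)$ and $z_q(t')$ are incomparable, so they lie in the same stage. By \eqref{move} we get $x'_q(t')-x'_p(t)\ge R-\delta$. By Observation~\ref{box} again, the new paths are at distance at least $R-\delta$.

The statement for caps follows by turning the diagram upside down and exchanging $x$ and $y$.
\end{proof}

\section{Finding a set with short cups and caps}\label{search}

This section proves Lemma~\ref{short}. Throughout, $Q$ is a nonempty tame set with an $(a,b)$-schedule. We look for two sets $A,B\subset Q$ with small neighborhoods such that all crossings between $A$ and $B$ happen near one lattice point. Chains in $A$ and in $B$ can then be joined into a convex polygon with little waste.

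\subsection{Pairings}
A \df{pairing} is a nonempty set $\F$ of ordered pairs of wires of $Q$ in which no two pairs have the same first entry or the same second entry. A pair of the form $(p,p)$ is allowed. Let $A(\F)$ and $B(\F)$ be the sets of first and of second entries. The \df{width} of $\F$ is the largest value of $d(p,q)$ over $(p,q)\in\F$. We also put
\[
W(\F)=|\Gamma(A(\F))|+|\Gamma(B(\F))|,\qquad \cost(\F)=W(\F)/|\F| .
\]
A linear order on $Q$ \df{separates} $\F$ if all of $A(\F)$ strictly precedes all of $B(\F)$, or the other way round.

The next lemma says that any order can be made to separate a pairing at a small price. Its proof starts from an extremal choice of the kind used to find expanders in graphs, as in \cite{KS}.

\begin{lemma}\label{split}
For every pairing $\F$ and every linear order on $Q$ there is a pairing $\F'$ such that
\begin{enumerate}
\item $A(\F')\subset A(\F)$ and $B(\F')\subset B(\F)$;
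\item the width of $\F'$ exceeds that of $\F$ by at most $2R$, and $\cost(\F')\le2^{2L}\cost(\F)$;
\item the order separates $\F'$, or $\F'$ consists of a single pair $(p,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varepsilon=1/M$. Choose a nonempty $\F_0\subset\F$ that minimizes $W(\F_0)/|\F_0|^{1-\varepsilon}$. Call the minimum $\varphi$ and let $m=|\F_0|$. Since $|\F|\le|Q|\le2^M$, we have
\[
\cost(\F_0)\le\varphi\le\cost(\F)\,|\F|^{\varepsilon}\le2\cost(\F).
\]
If $m=1$, take $\F'=\F_0$. Assume now that $m\ge2$.

Cut the order into a lower and an upper part so that the lower part contains exactly $\lfloor m/2\rfloor$ wires of $A(\F_0)$. Call a pair of $\F_0$ \df{low} if both its entries are in the lower part, \df{high} if both are in the upper part, and \df{mixed} otherwise. There are at most $2m/3$ low pairs and at most $2m/3$ high pairs. Let $\mu_1$ and $\mu_2$ be the numbers of mixed pairs whose first entry is in the lower and in the upper part, respectively.

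Join a low pair $(p,q)$ to a high pair $(p',q')$ if $d(p,p')\le2R$ or $d(q,q')\le2R$. Take a maximal matching in this bipartite graph, and let $\nu$ be its number of edges. Let $\F_1$ and $\F_2$ be the sets of unmatched low and unmatched high pairs, of sizes $m_1$ and $m_2$. No edge joins $\F_1$ to $\F_2$. Hence $\Gamma(A(\F_1))$ is disjoint from $\Gamma(A(\F_2))$, and likewise for $B$. With the convention $W(\emptyset)=0$, the choice of $\F_0$ gives
\[
\varphi m^{1-\varepsilon}=W(\F_0)\ge W(\F_1)+W(\F_2)\ge\varphi\bigl(m_1^{1-\varepsilon}+m_2^{1-\varepsilon}\bigr)\ge\varphi\,(m_1+m_2)(2m/3)^{-\varepsilon}.
\]
So $m_1+m_2\le(2/3)^{\varepsilon}m\le(1-\varepsilon/3)m$. This means that $\mu_1+\mu_2+2\nu\ge m/(3M)$, and so one of $\mu_1$, $\mu_2$, $\nu$ is at least $m/(12M)$.

If it is $\mu_1$ or $\mu_2$, let $\F'$ consist of the mixed pairs of that kind. If it is $\nu$, let $\F'$ contain the pair $(p,q')$ for each edge of the matching, where $(p,q)$ is the low end of the edge and $(p',q')$ the high end. By the triangle inequality, through $p'$ or through $q$, the distance $d(p,q')$ exceeds the width of $\F$ by at most $2R$. In all cases $\F'$ is a pairing that is separated by the order, and $W(\F')\le W(\F_0)$. Thus
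\[
\cost(\F')\le12M\cost(\F_0)\le24M\cost(\F)\le2^{2L}\cost(\F). \qedhere
\]
\end{proof}

\subsection{Locating the crossings}
Start with the pairing $\{(p,p):p\in Q\}$, which has width $0$ and cost $2$. Apply Lemma~\ref{split} with the order $<$. If the result is a single pair $(p,p)$, then $Y=\{p\}$ satisfies Lemma~\ref{short} and we are done.

Otherwise, after reversing all the pairs if necessary, we have a pairing in which every wire of $A=A(\F)$ starts above every wire of $B=B(\F)$. From here on $A$ and $B$ denote the two sides of the current pairing. They will only shrink and so remain disjoint, and each further use of Lemma~\ref{split} yields a separated pairing. An \df{$AB$-crossing} is a crossing of any wire of $A$ with any wire of $B$, paired or not. By the level of a wire at a given time we mean the level of its position.

\begin{claim}\label{binary}
After at most $2L$ further applications of Lemma~\ref{split}, there is a level $s$ such that at every $AB$-crossing the smaller of the levels of the two wires is at most $s$ and the larger is at least $s$.
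\end{claim}

\begin{proof}
We maintain integers $s_1\le s_2$ such that at every $AB$-crossing the larger level is at least $s_1$ and the smaller level is at most $s_2$. These properties persist when $A$ and $B$ shrink. Initially $s_1=0$ and $s_2=M$.

Suppose that $s_1<s_2$, and let $s=\lfloor(s_1+s_2)/2\rfloor$. Order the wires by the time at which they step from level $s$ to level $s+1$, and apply Lemma~\ref{split}. We obtain a time $t$, which we may take not to be a crossing time, such that all wires on one side of the pairing make this step before $t$ and all wires on the other side make it after $t$.

Now order the wires by their heights at time $t$, and apply Lemma~\ref{split} again. If $A$ is above $B$ at time $t$, then every $AB$-crossing is later than $t$. One of its two wires then has level at least $s+1$, and we replace $s_1$ by $s+1$. If $A$ is below $B$, then every $AB$-crossing is earlier than $t$. One of its two wires then has level at most $s$, and we replace $s_2$ by $s$. As $M+1\le2^L$, we reach $s_1=s_2$ after at most $L$ such halvings.
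\end{proof}

The pairing now has width at most $2R(2L+1)\le r$. Put
\[
s^-=\max\{0,s-2\Lambda\},\qquad s^+=\min\{M,s+2\Lambda\}.
\]
Classify the pairs $(p,q)$ by the points of $\pi_p$ and of $\pi_q$ at the levels $s^-$, $s$ and $s^+$, and keep a largest of the at most $2^{6L}$ classes. The resulting pairing $\F$ satisfies
\begin{equation}\label{finalcost}
\cost(\F)\le2\cdot2^{2L(2L+1)}\cdot2^{6L}=2^{4L^2+8L+1}.
\end{equation}
Each of $A$ and $B$ has a pin at each of the three levels. On each of these levels the two pins differ by at most $r$ in each coordinate, because the width is at most $r$.

\begin{claim}\label{window}
At every $AB$-crossing both wires have level between $s^-$ and $s^+$.
\end{claim}

\begin{proof}
Let the wires be $e$ and $e'$, in either order, and let their positions at the crossing be $v$ and $v'$. These points are incomparable.

Suppose that the level of $v$ exceeds $s^+$. Then $s^+=s+2\Lambda$, and the level of $v'$ is at most $s$ by Claim~\ref{binary}. Some coordinate of $v$ is smaller than that of $v'$, say the first. Thus
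\[
x(v)<x(v')\le x(\pi_{e'}(s))\le x(\pi_e(s))+r .
\]
So $\pi_e$ makes fewer than $r$ east steps between level $s$ and $v$. This part of $\pi_e$ has more than $2\Lambda$ steps, so it contains a section, and that section is flat. Since $Q$ is tame, the first point $w$ of the section lies on both paths. Comparing levels gives $v'\le w\le v$, a contradiction.

Suppose instead that the level of $v$ is less than $s^-$. Then the level of $v'$ is at least $s$, and some coordinate of $v$ is larger than that of $v'$, say the first. Now $x(v)>x(\pi_e(s))-r$, so the part of $\pi_e$ between $v$ and level $s$ contains a flat section. Its first point $w$ satisfies $v\le w\le v'$, again a contradiction.
\end{proof}

\subsection{Closing the polygon}\label{closing}
Let $u^-,u^+$ be the pins of $A$, and $v^-,v^+$ the pins of $B$, at the levels $s^-$ and $s^+$. For $p\in A$ and $q\in B$ we define four numbers:
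\begin{itemize}
\item $\alpha_1(p)$ is the largest length of a cup in $A$ from $p$, with all crossings before $u^-$;
\item $\alpha_2(p)$ is the largest length of a cap in $A$ to $p$, with all crossings after $u^+$;
\item $\beta_1(q)$ is the largest length of a cup in $B$ to $q$, with all crossings after $v^+$;
\item $\beta_2(q)$ is the largest length of a cap in $B$ from $q$, with all crossings before $v^-$.
\end{itemize}

\begin{claim}\label{join}
For all $p\in A$ and $q\in B$ we have $\alpha_1(p)+\alpha_2(p)+\beta_1(q)+\beta_2(q)<n$.
\end{claim}

\begin{proof}
Take a cup from $p$ to some $p'$ that attains $\alpha_1(p)$, and a cup from some $q'$ to $q$ that attains $\beta_1(q)$. We have $p'<q'$. By Claim~\ref{window}, at time $\tau(p',q')$ the wire $p'$ has already reached $u^-$, and $q'$ has not yet gone beyond $v^+$. So this crossing is later than all crossings of the first cup and earlier than all crossings of the second. The two cups therefore join into a cup from $p$ to $q$ of length $\alpha_1(p)+\beta_1(q)+1$.

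Similarly, take a cap from $q$ to some $q''$ that attains $\beta_2(q)$, and a cap from some $p''$ to $p$ that attains $\alpha_2(p)$. At time $\tau(p'',q'')$ the wire $q''$ has reached $v^-$ and $p''$ has not gone beyond $u^+$. So they join into a cap from $q$ to $p$ of length $\beta_2(q)+\alpha_2(p)+1$. Now apply Observation~\ref{polygon}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{short}]
The functions $\alpha_2$ and $\beta_1$ each take at most $2^L$ values. Choose $Y_A\subset A$ on which $\alpha_2$ is constant and $Y_B\subset B$ on which $\beta_1$ is constant, each of size at least $2^{-L}|\F|$. By \eqref{finalcost}, both sets satisfy
\[
|\Gamma(Y)|\le2^{4L^2+9L+1}|Y|\le2^{5L^2}|Y| .
\]

Let $p$ maximize $\alpha_1$ on $Y_A$, and let $q$ maximize $\beta_2$ on $Y_B$. Divide a cup or cap at the appropriate pin and apply Observation~\ref{basic}(2) and~(3). This gives
\begin{align*}
\cupl(Y_A)&\le\alpha_1(p)+a-x(u^-), & \capl(Y_A)&\le y(u^+)+\alpha_2(p),\\
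\cupl(Y_B)&\le x(v^+)+\beta_1(q), & \capl(Y_B)&\le\beta_2(q)+b-y(v^-).
\end{align*}
Since $x(u^-)\ge x(v^-)-r$ and $y(u^+)\le y(v^+)+r$, we have
\[
x(v^+)-x(u^-)+y(u^+)-y(v^-)\le(s^+-s^-)+2r\le42r=210LR\le kR/2 .
\]
Adding the four bounds and using Claim~\ref{join} and \eqref{params}, we obtain
\[
\cupl(Y_A)+\capl(Y_A)+\cupl(Y_B)+\capl(Y_B)\le n+M+kR/2=2M-kR/2 .
\]
Hence one of $Y_A$ and $Y_B$ satisfies $\cupl(Y)+\capl(Y)\le M-kR/4$. This proves Lemma~\ref{short}, and with it Theorem~\ref{main}.
\end{proof}

\section{Further remarks}

The constants have not been optimized. The exponent $3$ arises as follows. There are $O(\log n)$ rounds, and each makes $O(\log n)$ selections, namely the steps of the binary search and the choices of the points $w_i$. Each selection costs a factor polynomial in $n$. The two kinds of selection are linked. The search inflates the width from $R$ to about $R\log n$, and this is why $k$ has to be of order $\log n$.

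The argument does not give $g(n)\le n^{O(1)}2^n$, let alone the conjectured exact value. As long as the excess shrinks only by a constant factor in each round, a polynomial bound would require the average round to lose only a constant factor. We do not know how to achieve this.

\end{document}
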